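\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\setR}{\mathbb{R}}
\newcommand{\disc}{\mathbb{D}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A freely moving Helfrich shell in a viscous fluid]{Global weak solutions for a freely moving Helfrich shell in a three-dimensional generalized Newtonian fluid}
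\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a closed elastic shell with Canham--Helfrich energy that is carried by a three-dimensional incompressible fluid with inertia. The fluid may be Newtonian or have a shear-dependent viscosity with any exponent $p>6/5$. The bending energy is neither linearized nor regularized, the shell is not damped, and the displacement is unrestricted in direction and size. We prove that for all data of finite energy a weak solution exists until the shell touches itself or the wall. Curvature can concentrate only at a locally finite set of times, and the solution continues past them. In the whole space, without forcing and spontaneous curvature, it exists for all times if the initial energy lies below the Li--Yau threshold.
\end{abstract}

\maketitle

\section{Introduction}

Weak solutions for a three-dimensional viscous fluid coupled to a thin elastic structure were constructed for plates in \cite{CDEG,Gr} and for linearly elastic Koiter shells in \cite{LR}. Lengeler \cite{Le} extended the latter result to generalized Newtonian fluids with $p>6/5$, using the Lipschitz truncation of \cite{DRW,BDS}. Muha and Schwarzacher \cite{MS} treated the nonlinear Koiter energy; see \cite{MR} for slip conditions. In all of these works the structure moves along a prescribed direction. It is a graph over its rest state, and the theory stops when this description degenerates, which may happen long before any collision. Unrestricted motions have been handled for beams in the plane \cite{KSS} and for viscoelastic bodies of second grade \cite{BKS}, where the energy controls the deformation in $C^1$. The bending energy of a shell in space is scale invariant and gives no such control. The basic geometrically exact model is that of Canham and Helfrich \cite{Ca,He}. For its coupling to the Navier--Stokes equations, Cheng, Coutand, and Shkoller \cite{CCS} obtained solutions for smooth data and short times. Local well-posedness is also known for inextensible variants without inertia \cite{KoL} or without a bulk fluid \cite{ALP}. For large data and large times, weak solutions have been constructed for a phase-field regularization \cite{DLL}. To our knowledge there is no such result for the Navier--Stokes equations with a sharp Helfrich interface. If the interface carries only surface tension, the available large-data theory either replaces it by a varifold \cite{Ab} or adds a diffusive term to its law of motion \cite{AR,LST}.

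In the present paper we construct weak solutions for the sharp-interface problem, for all data of finite energy and all $p>6/5$, up to the first contact. The shell is an embedded surface at every time, and the momentum equation contains no defect measure. There are three difficulties. First, the elastic force is quadratic in the curvature, which the energy bounds only in $L^2$. Because of the inertia of the fluid, we have no bound for this force at fixed times beyond what the energy gives. In \cite{MS} additional regularity is obtained by testing with difference quotients of the height function. Here there is no height function, since a surface with square integrable curvature need not be a graph at any scale. Instead, we compare each dyadic increment of the mean curvature with the time average of the elastic force over one period of the corresponding bending wave. The errors are quadratic in the curvature and can be absorbed where it does not concentrate. Second, this absorption requires approximate surfaces that are known to be better than the energy class. We obtain them from a splitting scheme which runs the mean curvature flow whenever the derivative of the curvature is very large. In that regime the flow lowers Helfrich's energy so quickly that its total duration tends to zero. Third, the curvature may concentrate in finite time. We show that, unless contact occurs, the limit is again an embedded surface and a fixed amount of energy is lost. The solution can then be restarted as in Struwe's work \cite{St} on the harmonic map flow. Our treatment of rough surfaces rests on the regularity theorems of Bi and Zhou \cite{BZ} and of Rupp and Scharrer \cite{RS}, which build on \cite{To,MSv}.

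The paper is organized as follows. Subsections 1.1--1.3 contain the energy, the coupled system, and the formal estimates. Section 2 is concerned with surfaces whose curvature is square integrable. The main result is Theorem \ref{thm:main} in Section 3. Its central estimate is proved in Subsection 3.1. We construct approximate solutions in Subsection 3.2, pass to the limit in Subsection 3.3, and continue the solution in Subsection 3.4. The appendix states the results that we quote.

We write $B_r(x)$ for open balls in $\setR^3$, $\disc_r$ for the open disc of radius $r$ about $0\in\setR^2$, and $D\bu$ for the symmetric gradient. For a function on a surface $\Gamma$, the norm in $L^2(B_r(x))$ is taken over $\Gamma\cap B_r(x)$. Measures converge in the weak$^*$ sense, and $\Theta(\mu,x):=\lim_{r\to0}\mu(B_r(x))/(\pi r^2)$ is the density of $\mu$ at $x$.

\subsection{Helfrich's energy}

Let $\Gamma\subset\setR^3$ be a closed, connected, embedded surface, for the moment smooth. We denote by $\chi$ the indicator function of the region it encloses, by $\mu$ its area measure, by $|\Gamma|$ its area, and by $\bnu$ its outer unit normal. We set $P:=\id-\bnu\otimes\bnu$, $A:=\nabla_\Gamma\bnu$, $H:=\operatorname{tr}A$, and $G:=(H^2-|A|^2)/2$, so that $G$ is the Gauss curvature. The covariant derivative of $A$ is written $\nabla A$. Indices and primes on $\Gamma$ are inherited by these quantities. The elastic energy is
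\[
\E(\Gamma):=\frac\kappa2\int (H-c_0)^2\ d\mu+\gamma(|\Gamma|).
\]
Here $\kappa>0$ is the bending rigidity, $c_0\in\setR$ is the spontaneous curvature, and $\gamma\in C^2([0,\infty))$ is nonnegative with $\gamma(a)\to\infty$ as $a\to\infty$. A linear $\gamma$ describes surface tension, and a quadratic one describes resistance to changes of the total area. We omit the integral of $G$, which exerts no force.

If $\Gamma$ moves with a smooth field $\bphi$ on $\setR^3$, the material derivatives of $d\mu$ and $H$ are $P:\nabla\bphi\,d\mu$ and $-\bnu\cdot\Delta_\Gamma\bphi-2A:\nabla\bphi$, where $\Delta_\Gamma\bphi=(P:\nabla^2)\bphi-H(\bnu\cdot\nabla)\bphi$. Hence the first variation is
\begin{equation}\label{eq:var}
\begin{aligned}
\delta\E(\Gamma)\bphi={}&\kappa\int(H-c_0)\Big(-\bnu\cdot(P:\nabla^2)\bphi+(H\bnu\otimes\bnu-2A):\nabla\bphi\Big)\ d\mu\\
&+\int\Big(\frac\kappa2(H-c_0)^2+\gamma'(|\Gamma|)\Big)P:\nabla\bphi\ d\mu .
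\end{aligned}
\end{equation}
Integration by parts turns this into $\int F\,\bnu\cdot\bphi\,d\mu$ with
\[
F:=\kappa\Big(-\Delta_\Gamma H-(H-c_0)|A|^2+\frac12H(H-c_0)^2\Big)+\gamma'(|\Gamma|)H.
\]
We shall only use \eqref{eq:var}. Like the divergence form of the Willmore operator in \cite{Ri}, it makes sense for $A\in L^2(\mu)$. Note that each of its terms that is quadratic in the curvature contains a factor $H$.

\subsection{Statement of the problem}

Let $\Omega\subset\setR^3$ be any domain; $\Omega=\setR^3$ is allowed. A massless shell $\Gamma(t)\subset\Omega$ separates two incompressible fluids of density $1$. Their extra stress tensors, $S^+$ inside and $S^-$ outside, map symmetric matrices to symmetric matrices. We assume that for some $6/5<p<\infty$ and $c_S>0$:
\begin{itemize}
\item $S^\pm$ is continuous and $S^\pm(0)=0$,
\item $|S^\pm(D)|\le c_S(1+|D|^{p-1})$ and $S^\pm(D):D\ge |D|^p/c_S-c_S$,
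\item $(S^\pm(D)-S^\pm(D')):(D-D')>0$ for $D\ne D'$.
\end{itemize}
This covers Newtonian fluids and the stress tensors of \cite{Le}. With $S(\chi,D):=\chi S^+(D)+(1-\chi)S^-(D)$, the velocity $\bu$, the pressure $\varpi$, and the shell satisfy
\begin{equation}\label{eq:sys}
\begin{aligned}
\pa_t\bu+(\bu\cdot\nabla)\bu-\dv\big(S(\chi,D\bu)-\varpi\id\big)=\ff,\quad\dv\bu&=0&&\text{in }\Omega\setminus\Gamma(t),\\
[\bu]=0,\quad [S(\chi,D\bu)-\varpi\id]\,\bnu=F\bnu,\quad V&=\bu\cdot\bnu&&\text{on }\Gamma(t),\\
\bu&=0&&\text{on }\pa\Omega,\\
\Gamma(0)=\Gamma_0,\quad\bu(0)&=\bu_0.
\end{aligned}
\end{equation}
Here $\ff$ is a body force, $[\,\cdot\,]$ is the outer minus the inner trace, and $V$ is the normal velocity of the shell. Functions on $\Omega$ are always extended by $0$.

\subsection{Formal a-priori estimates}

Let $E(t):=\frac12\norm{\bu(t)}_{L^2}^2+\E(\Gamma(t))$. Multiplying the momentum equation by $\bu$ and using $\frac{d}{dt}\E(\Gamma(t))=\int FV\,d\mu$, we obtain, with equality,
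\begin{equation}\label{eq:energy}
E(t)+\int_0^t\int_\Omega S(\chi,D\bu):D\bu\ dxds\le E(0)+\int_0^t\int_\Omega\ff\cdot\bu\ dxds.
\end{equation}
By Gronwall's lemma this bounds $\norm{\bu(t)}_{L^2}$, $|\Gamma(t)|$, and $\norm{H}_{L^2(\Gamma(t))}$ on bounded time intervals $I$. Korn's inequality on a ball $B\subset\setR^3$ and interpolation then bound $\bu$ in $L^p(I,W^{1,p}(B))$ and in $L^{5p/3}(I\times B)$. For the rest of the paper we fix
\[
q:=\min\{5p/6,\,p',\,2\}>1,\qquad \alpha:=\tfrac14(1-1/q).
\]
Thus $\bu\otimes\bu$ and $S(\chi,D\bu)$ are bounded in $L^q(I\times B)$.

These bounds exclude neither oscillation nor concentration of the curvature. The following heuristic explains the time scale in our additional estimate. A bending wave of length $r$ has stiffness $r^{-4}$ and moves a fluid layer of thickness $r$, so its period is $r^{5/2}$. Over one period its elastic energy is comparable to the kinetic energy in this layer. The latter is small, because $\bu$ is integrable to a power greater than $2$.

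\section{Variable surfaces}

\begin{Definition}
A compact, connected set $\Gamma\subset\setR^3$ is an \emph{admissible surface} if each of its points has a relatively open neighborhood which is the image of a disc under a conformal bi-Lipschitz map $X$ of class $W^{2,2}$.
\end{Definition}

Smooth closed connected surfaces are admissible. We recall some standard facts; see \cite{KL,RS}. An admissible surface encloses a bounded region, and $\nabla\chi=-\bnu\mu$.\footnote{$\Gamma$ is an orientable Lipschitz manifold whose complement has two components. The associated current is the boundary of a compactly supported, integer-valued $BV$ function, which is constant on each component.} We have $A\in L^2(\mu)$ and $\int P:\nabla\bphi\,d\mu=\int H\bnu\cdot\bphi\,d\mu$. Blow-ups of $X$ subconverge to conformal linear maps, so $\Theta(\mu,\cdot)=1$ on $\Gamma$. With $\ell:=|\pa_1X|$ we have, in the weak sense,
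\begin{equation}\label{eq:conf}
\Delta X=-\ell^2H\bnu,\qquad-\Delta\log\ell=\ell^2G,\qquad |A|\le\ell^{-2}|\nabla^2X|.
\end{equation}

From now on $c$ denotes constants that depend at most on $p$, and $\eps\in(0,1)$ is a number that is small in terms of finitely many of them. Furthermore, $K\subset\setR^3$ is compact and $0<R\le1$. Constants $C$ may also depend on $K$, $R$, $\kappa$, $c_0$, and $\gamma$.

\begin{Definition}\label{def:reg}
An admissible surface $\Gamma$ is \emph{$R$-regular} if for every $x\in\Gamma$ there is a conformal map $X\in W^{2,2}(\disc_R,\setR^3)$ with $X(0)=x$ such that
\begin{gather*}
\tfrac12|z-\tilde z|\le|X(z)-X(\tilde z)|\le2|z-\tilde z|\quad\text{for }z,\tilde z\in\disc_R,\\
\Gamma\cap B_{R/2}(x)\subset X(\disc_R)\subset\Gamma,\qquad\norm{\nabla^2X}_{L^2(\disc_R)}\le\eps.
\end{gather*}
\end{Definition}

This property persists if $R$ is decreased. Let $\eps_1>0$ be the number that Theorem \ref{thm:BZ} assigns to $\eps$. For a pair of measures $(\mu,\lambda)$ consider the condition
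\begin{equation}\label{eq:small}
\mu(\overline B_\rho(x))<(1+\eps_1)\pi\rho^2,\qquad\lambda(\overline B_\rho(x))<\eps_1^2.
\end{equation}
We call $\Gamma$ \emph{strictly $R$-regular} if at every $x\in\Gamma$ the pair $(\mu,H^2\mu)$ satisfies \eqref{eq:small} for some $\rho\ge2R$. By Theorem \ref{thm:BZ} such a surface is $R$-regular.

\begin{Remark}\label{rem:open}\rm
The measure of a closed ball is upper semicontinuous, jointly in the measure and the center. This has two consequences.

(a) If \eqref{eq:small} holds at every point of a compact set for some radius, the radii can be chosen bounded from below. In particular, every admissible surface is strictly $R$-regular for some $R$.

(b) Let admissible surfaces $\Gamma_n$ converge to a compact set in Hausdorff distance, and let $\mu_n\to\mu$ and $H_n^2\mu_n\to\lambda$. If \eqref{eq:small} holds at every point of this set with some $\rho\ge2R$, then $\Gamma_n$ is strictly $R$-regular for large $n$.
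\end{Remark}

\begin{Lemma}\label{lem:loc}
Let $\Gamma$ be $R$-regular, $x\in\Gamma$, and $r\le R/2$. Then $r^2/c\le\mu(B_r(x))\le cr^2$ and $\norm{A}_{L^2(B_{R/2}(x))}\le c\eps$. If $g$ is Lipschitz with mean value $\bar g$ over $\Gamma\cap B_r(x)$, then $\norm{g-\bar g}_{L^2(B_r(x))}\le cr\norm{\nabla_\Gamma g}_{L^2(B_{4r}(x))}$. Moreover, there is a unit vector $\be$ with
\begin{equation}\label{eq:flat}
\norm{\bnu-\be}_{L^2(B_r(x))}+\sup_{y\in\Gamma\cap B_r(x)}|(y-x)\cdot\be|\le cr\norm{A}_{L^2(B_{4r}(x))}.
\end{equation}
\end{Lemma}

\begin{proof}
We have $X(\disc_{r/2})\subset\Gamma\cap B_r(x)\subset X(\disc_{2r})\subset B_{4r}(x)$. Together with \eqref{eq:conf} and Poincar\'e's inequality on $\disc_{2r}$ this gives the first assertions. Let $\be$ be a unit vector closest to the mean value of $\bnu\circ X$ over $\disc_{2r}$. By the Sobolev--Poincar\'e inequality, $\norm{\bnu\circ X-\be}_{L^4(\disc_{2r})}\le cr^{1/2}\norm{A}_{L^2(B_{4r}(x))}$. Since $|\nabla(X\cdot\be)|\le c|\bnu\circ X-\be|$, the inequalities of H\"older and Morrey yield \eqref{eq:flat}.
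\end{proof}

By a covering argument, $|\Gamma|+\norm{A}_{L^2(\Gamma)}\le C$ for all $R$-regular $\Gamma\subset K$.

\begin{Proposition}\label{prop:comp}
Every sequence of $R$-regular surfaces $\Gamma_n\subset K$ has a subsequence that converges to an $R$-regular surface $\Gamma$ in the following sense. We have $\Gamma_n\to\Gamma$ in Hausdorff distance, $\chi_n\to\chi$ in $L^1(\setR^3)$, $\int G_n\,d\mu_n\to\int G\,d\mu$, and
\begin{equation}\label{eq:conv}
\int\psi(y,\bnu_n)+\Psi(y,\bnu_n):A_n\ d\mu_n\to\int\psi(y,\bnu)+\Psi(y,\bnu):A\ d\mu
\end{equation}
for all continuous $\psi$ and $\Psi$. If $(\chi_n)$ converges in the sense of distributions, no subsequence is needed.
\end{Proposition}

\begin{proof}
For a subsequence, $\Gamma_n$ converges to a compact, connected set $\Gamma$ and, by the bound in $BV$, $\chi_n$ converges in $L^1$ to an indicator function $\tilde\chi$. Let $\Gamma_n\ni x_n\to x$. The corresponding charts $X_n$ subconverge uniformly, weakly in $W^{2,2}$, and strongly in $W^{1,s}$ for all $s<\infty$. The limit has the properties of Definition \ref{def:reg}, so $\Gamma$ is $R$-regular.

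We cover $\Gamma$ by finitely many balls $B_{R/4}(x)$ and use a smooth partition of unity. For a further subsequence, each chart has a fixed orientation relative to $\bnu_n$. In a chart the normal and the area element are continuous functions of $\nabla X_n$, and $A_n$ is in addition linear in $\nabla^2X_n$. This gives \eqref{eq:conv} for some unit normal field $\tilde\bnu$, and thus $\nabla\tilde\chi=-\tilde\bnu\mu$. Hence $\tilde\chi$ is nonzero, compactly supported, and locally constant off $\Gamma$. It follows that $\tilde\chi=\chi$ and $\tilde\bnu=\bnu$. For a member $\xi$ of the partition, \eqref{eq:conf} gives $\int\xi G_n\,d\mu_n=\int\nabla(\xi\circ X_n)\cdot\nabla\log\ell_n\,dz$. The first factor converges strongly in $L^2$ and the second one weakly. The last claim holds because $\chi$ determines $\Gamma$.
\end{proof}

We denote this convergence by $\Gamma_n\to\Gamma$. By \eqref{eq:conv} and duality, the $L^2$-norms of $H$ and $A$ over open sets are lower semicontinuous, and so is $\E$.

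\begin{Lemma}\label{lem:smooth}
For every strictly $R$-regular $\Gamma$ there are smooth, strictly $R$-regular surfaces $\Gamma_n\to\Gamma$ with $\E(\Gamma_n)\to\E(\Gamma)$. In particular, $\int G\,d\mu\in2\pi\mathbb{Z}$.
\end{Lemma}

\begin{proof}
The construction is well known, cf.\ \cite{KL}. The transition maps between charts are conformal, so they make $\Gamma$ a smooth manifold. The inclusion $\iota:\Gamma\to\setR^3$ lies in $W^{2,2}\cap W^{1,\infty}$. Mollification in charts and a partition of unity give smooth, uniformly Lipschitz maps $\iota_n\to\iota$ in $W^{2,2}$. By Poincar\'e's inequality in two dimensions, $d\iota_n$ is uniformly close to values that $d\iota$ takes at nearby points. Hence the $\iota_n$ are uniformly nondegenerate immersions, and $\mu_n\to\mu$, $H_n^2\mu_n\to H^2\mu$.

If infinitely many $\iota_n$ had a double point, \eqref{eq:mono} would give a point $x\in\Gamma$ with $2\pi\le\frac32\rho^{-2}\mu(\overline B_\rho(x))+\int_{\overline B_\rho(x)}H^2\,d\mu$ for all $\rho$. This contradicts $\Theta(\mu,x)=1$. So the $\iota_n$ are embeddings for large $n$. We conclude by Remark \ref{rem:open}, Proposition \ref{prop:comp}, and the Gauss--Bonnet theorem.
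\end{proof}

The next proposition describes limits when there is no common $R$.

\begin{Proposition}\label{prop:lim}
Let $\Gamma_n\subset K$ be admissible. Assume that $\chi_n\to\chi\neq0$ in $L^1$, $\mu_n\to\mu$, $H_n^2\mu_n\to\lambda$, and that $\Theta(\mu,x)<2$ for all $x$. Then $\chi$ and $\mu$ belong to an admissible surface $\Gamma$, and
\begin{equation}\label{eq:drop}
\E(\Gamma)+\frac\kappa2\max_x\lambda(\{x\})\le\lim_{n\to\infty}\E(\Gamma_n).
\end{equation}
If $\lambda(\{x\})<\eps_1^2$ for all $x$, there is an $R>0$ such that $\Gamma_n$ is $R$-regular for large $n$.
\end{Proposition}

\begin{proof}
By Proposition \ref{prop:var}, $\mu$ is an integral varifold with square integrable mean curvature. Since $|\nabla\chi|\le\mu$, it is nonzero. Let $\Gamma$ be a Hausdorff limit of a subsequence. By \eqref{eq:mono}, each $x\in\Gamma$ with $\lambda(\{x\})<\pi$ lies in $\supp\mu$. Thus $\Gamma\setminus\supp\mu$ is finite and relatively open in the connected set $\Gamma$. It is therefore empty, and the whole sequence converges to $\Gamma=\supp\mu$.

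Suppose that $\Theta(\mu,x)=1$ and $\lambda(\{x\})<\eps_1^2$. Then \eqref{eq:small} holds for some $\rho$, and by Theorem \ref{thm:BZ} the surfaces $\Gamma_n$ have charts of a fixed size around points $x_n\to x$. The proof of Proposition \ref{prop:comp} applies near $x$. It shows that $|\nabla\chi|=\mu$ and that \eqref{eq:conv} holds in a neighborhood of $x$. Since the density is an integer $\mu$-almost everywhere, $\mu$-almost every $x$ is such a point. Hence $\mu=|\nabla\chi|$. Now Theorem \ref{thm:RS} gives $\Theta(\mu,\cdot)=1$ on $\Gamma$, and $\Gamma$ is admissible by Theorem \ref{thm:BZ}.

Consequently \eqref{eq:conv} holds locally outside the finite set of points with $\lambda(\{x\})\ge\eps_1^2$. Near these points we use $\int_{B_\rho(x)}|H_n|\,d\mu_n\le\mu_n(B_\rho(x))^{1/2}\norm{H_n}_{L^2}$. Since $\mu$ has no atoms, we obtain $\int H_n\,d\mu_n\to\int H\,d\mu$ and $H^2\mu\le\lambda$, and \eqref{eq:drop} follows. The last claim follows from Remark \ref{rem:open}.
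\end{proof}

We now decompose the mean curvature into dyadic increments. Fix a radial function $\omega\in C_0^\infty(B_1(0))$ whose restriction to a plane through $0$ has integral $1$ and vanishing second moments. Let $k(z):=4\omega(2z)-\omega(z)$ and
\begin{gather*}
\langle H\rangle_r(x):=\frac1{r^2}\int H(y)\,\omega\Big(\frac{y-x}r\Big)\,d\mu(y),\\
Z_r(x):=\langle H\rangle_{r/2}(x)-\langle H\rangle_r(x)=\frac1{r^2}\int H(y)\,k\Big(\frac{y-x}r\Big)\,d\mu(y).
\end{gather*}
For $j\ge0$ we set $r_j:=2^{-j}R/60$ and
\[
a_j(\Gamma):=\sup_{x\in\Gamma}\norm{A}_{L^2(B_{r_j}(x))},\qquad d_j(\Gamma):=\sup\Big(\sum_i|r_jZ_{r_j}(x_i)|^2\Big)^{1/2}.
\]
The second supremum is taken over all finite families $(x_i)\subset\Gamma$ whose mutual distances lie in $[r_j,2r_0]$. By covering, replacing $r_j$ in the definition of $a_j$ by a fixed multiple, or allowing all centers $x\in\setR^3$, changes $a_j$ at most by a factor $c$.

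\begin{Lemma}\label{lem:ell}
If $\Gamma\subset K$ is smooth and $R$-regular, then
\[
\sum_j2^{\alpha j}a_j\le c+c\sum_j2^{\alpha j}d_j,\qquad\norm{H-\langle H\rangle_{r_i}}_{L^2(\Gamma)}\le C\sum_{j\ge i}d_j.
\]
\end{Lemma}

\begin{proof}
Since $\Gamma$ is smooth, $H=\langle H\rangle_{r_i}+\sum_{j\ge i}Z_{r_j}$ on $\Gamma$. For $x\in\Gamma$ we have
\[
\norm{Z_{r_j}}_{L^2(B_{r_i}(x))}\le c\min\{1,2^{j-i}\}\,d_j.
\]
For $j\le i$ this follows from $|Z_{r_j}|\le d_j/r_j$. For $j>i$, divide space into cubes of side $r_j$, and in each cube choose a point of $\Gamma\cap B_{r_i}(x)$ that nearly maximizes $|Z_{r_j}|$. These points split into eight families as in the definition of $d_j$. Taking $i=0$ and covering $\Gamma$, we obtain the second claim.

Let $m_i:=\sup_{x\in\Gamma}\norm{H}_{L^2(B_{r_i}(x))}$. Since $|\langle H\rangle_{r_0}|\le c/r_0$, we have $m_i\le c2^{-i}+c\sum_j\min\{1,2^{j-i}\}d_j$. As $0<\alpha<1$, this gives
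\[
\sum_i2^{\alpha i}m_i\le c+c\sum_j2^{\alpha j}d_j.
\]
Choose a chart $X$ for each $x\in\Gamma$, and let $b_j$ be the supremum of $\norm{\nabla^2X}_{L^2(\disc_{r_j})}$ over these charts. On $\disc_{r_j}$ we split $X$ into the Newtonian potential of $\Delta X$ and a harmonic map. By \eqref{eq:conf} the Hessian of the first part has $L^2$-norm at most $cm_j$. The squared Hessian of the second part is subharmonic. Hence $b_{j+1}\le\frac12b_j+cm_j$. We multiply by $2^{\alpha(j+1)}$, sum, and use $b_0\le1$ and $a_j\le cb_j$.
\end{proof}

Finally, we show that the mean curvature flow lowers the energy of regular surfaces on which $\nabla A$ is large. The use of small local curvature to absorb the reaction terms is familiar from \cite{KS02}.

\begin{Lemma}\label{lem:mcf}
Let $(\Gamma^\sigma)$ be a smooth mean curvature flow of $R$-regular surfaces in $K$. Then $\int|A|^4\,d\mu\le c\eps^2\norm{\nabla A}_{L^2}^2+C$, and
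\[
\frac{d}{d\sigma}\E(\Gamma^\sigma)\le-\frac\kappa4\norm{\nabla A}_{L^2}^2\qquad\text{whenever }\norm{\nabla A}_{L^2}\ge C.
\]
\end{Lemma}

\begin{proof}
We apply Ladyzhenskaya's inequality to $|A|\circ X$ on $\disc_R$ and sum over the charts centered at a maximal $R/2$-separated set. This gives the first estimate. By the Gauss--Bonnet theorem and Proposition \ref{prop:mcf},
\[
\frac{d}{d\sigma}\int H^2\,d\mu=\frac{d}{d\sigma}\int|A|^2\,d\mu\le-2\norm{\nabla A}_{L^2}^2+2\int|A|^4\,d\mu.
\]
Moreover, $|\frac{d}{d\sigma}\int H\,d\mu|\le c\int|A|^3\,d\mu$ and $|\frac{d}{d\sigma}|\Gamma^\sigma||\le C$. By Young's inequality, for small $\eps$,
\[
\frac{d}{d\sigma}\E(\Gamma^\sigma)\le-\kappa\norm{\nabla A}_{L^2}^2+2\kappa\int|A|^4\,d\mu+C\le-\frac\kappa2\norm{\nabla A}_{L^2}^2+C.\qedhere
\]
\end{proof}

\section{Main result}

Let $L^2_{\dv}(\Omega)$ be the closure in $L^2$ of the solenoidal fields in $C_0^\infty(\Omega)$. We call the data $(\ff,\bu_0,\Gamma_0)$ \emph{admissible} if $\ff\in L^2_{\rm loc}([0,\infty),L^2(\Omega))$, $\bu_0\in L^2_{\dv}(\Omega)$, and $\Gamma_0\subset\Omega$ is an admissible surface.

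\begin{Definition}
A couple $(\Gamma,\bu)$ is a weak solution of \eqref{eq:sys} in $[0,T)$ if the following holds.
\begin{itemize}
\item Each $\Gamma(t)\subset\Omega$ is an admissible surface, $\Gamma(0)=\Gamma_0$, $\chi\in C([0,T),L^1(\setR^3))$, and $|\Gamma(t)|+\norm{A}_{L^2(\Gamma(t))}$ is locally bounded in $[0,T)$.
\item The field $\bu\in L^p_{\rm loc}([0,T),W^{1,p}_{\rm loc}(\setR^3))$ is weakly continuous with values in $L^2_{\dv}(\Omega)$, and $\bu(0)=\bu_0$.
\item We have $\pa_t\chi+\dv(\chi\bu)=0$ in the sense of distributions on $(0,T)\times\setR^3$, and for all solenoidal $\bphi\in C_0^\infty((0,T)\times\Omega)$
\end{itemize}
\begin{equation}\label{eq:weak}
\int_0^T\!\!\int_\Omega-\bu\cdot\pa_t\bphi+\big(S(\chi,D\bu)-\bu\otimes\bu\big):D\bphi-\ff\cdot\bphi\ dxdt+\int_0^T\delta\E(\Gamma(t))\bphi\ dt=0.
\end{equation}
\end{Definition}

The condition on $\pa\Omega$ is contained in the regularity of the extension by $0$. We say that \emph{contact} occurs at $T<\infty$ if there are times $t_n\nearrow T$ such that the area measures of $\Gamma(t_n)$ converge to a measure $\mu$ whose support meets $\pa\Omega$ or which satisfies $\Theta(\mu,x)\ge2$ at some point $x$.

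\begin{Theorem}\label{thm:main}
Let $6/5<p<\infty$. For arbitrary admissible data there exist $T^*\in(0,\infty]$ and a weak solution of \eqref{eq:sys} in $[0,T^*)$ with the following properties.
\begin{itemize}
\item[\rm(a)] The energy inequality \eqref{eq:energy} holds for all $t<T^*$.
\item[\rm(b)] Either $T^*=\infty$, or contact occurs at $T^*$.
\item[\rm(c)] The interval $[0,T^*)$ is the union of intervals $[T_i,T_{i+1})$, with only finitely many $T_i$ in any bounded set. On each compact subset of $[T_i,T_{i+1})$ the surfaces $\Gamma(t)$ are $R$-regular with a common $R>0$.
\item[\rm(d)] For almost every $t$ the surface $\Gamma(t)$ is of class $C^{1,\alpha}$.
\end{itemize}
\end{Theorem}

\begin{Corollary}\label{cor:global}
Let $\Omega=\setR^3$. If $T^*<\infty$, then $\limsup_{t\to T^*}\int_{\Gamma(t)}H^2\,d\mu\ge32\pi$. In particular, $T^*=\infty$ provided that $\ff=0$, $c_0=0$, and
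\[
\frac12\norm{\bu_0}_{L^2}^2+\E(\Gamma_0)<16\pi\kappa+\min_{a\ge a_*}\gamma(a),
\]
where $a_*$ is the area of the sphere that encloses the same volume as $\Gamma_0$.
\end{Corollary}

\begin{proof}
The first claim follows from (b) and Proposition \ref{prop:var}. The enclosed volume is constant, so $|\Gamma(t)|\ge a_*$ by the isoperimetric inequality. Now (a) gives the second claim.
\end{proof}

For increasing $\gamma$, the corollary admits all data whose energy exceeds that of the round sphere at rest by less than $8\pi\kappa$. Surfaces with $\int H^2\,d\mu<32\pi$ exist in every genus \cite{Ku}. We make no claim about uniqueness or about the evolution after contact. Nor do we treat unequal densities, or shells with mass, shear elasticity, or a pointwise inextensibility constraint. In particular, Theorem \ref{thm:main} concerns a different shell model than \cite{Le,MS} and does not contain those results.

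\subsection{Compactness}

The following lemma is the core of the proof. It says that an increment of the mean curvature of a surface $\Gamma$ can be read off from the elastic force of any nearby surface $\Gamma'$. The test function does not depend on $\Gamma'$, and nearness is measured only through the enclosed regions.

\begin{Lemma}\label{lem:key}
Let $\Gamma\subset K$ be smooth and $R$-regular, $x\in\Gamma$, and $r\le r_0$. There is a solenoidal field $\bphi\in C_0^\infty(B_{2r}(x))$, with $|\nabla^i\bphi|\le cr^{-i}$ for $0\le i\le3$, such that every smooth, $R$-regular $\Gamma'\subset K$ satisfies
\begin{equation}\label{eq:key}
r\,\big|Z_r(x)+\kappa^{-1}\delta\E(\Gamma')\bphi\big|\le c(a^2+a'^2)+C(w+r^2).
\end{equation}
Here $Z_r$ belongs to $\Gamma$, $a:=\norm{A}_{L^2(B_{13r}(x))}$, $a':=\norm{A'}_{L^2(B_{13r}(x))}$, and
\[
w:=\sup\Big\{\frac1{r^3}\int(\chi-\chi')(y)\,\xi\Big(\frac{y-x}r\Big)\,dy\ \Big|\ \xi\in C_0^1(B_4(0)),\ \norm{\xi}_{C^1}\le1\Big\}.
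\]
Furthermore,
\begin{equation}\label{eq:tail}
r\,|Z_r(x)|\le ca^2+cr\norm{\nabla A}_{L^2(B_{4r}(x))}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\be$ be the vector from \eqref{eq:flat} for $\Gamma$, $x$, and the radius $3r$. We write $z=(y-x)/r=\bar z+z_3\be$ with $\bar z\perp\be$, and denote by $\bar\nabla$, $\bar\Delta$ the gradient and the Laplacian in $\bar z$. On the plane $\be^\perp$ the function $k$ is radial and supported in the unit disc, and $\int k\,d\bar z=\int|\bar z|^2k\,d\bar z=0$. Its Newtonian potential $\psi$ is therefore supported in the unit disc, and $\int\psi\,d\bar z=\frac14\int|\bar z|^2k\,d\bar z=0$. Repeating this argument we find a smooth $\theta$, supported in the unit disc, with $\bar\Delta\theta=\psi$. Let $\zeta\in C_0^\infty(-1,1)$ be equal to $1$ on $[-1/2,1/2]$, and set
\[
\bphi(y):=\zeta(z_3)\psi(\bar z)\,\be-\zeta'(z_3)\bar\nabla\theta(\bar z),\qquad g(y):=\zeta(z_3)k(\bar z).
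\]
The field $\bphi$ is solenoidal and has the asserted support and bounds.

\emph{Step 1: surfaces in a slab.} Assume that
\begin{equation}\label{eq:slab}
\Gamma'\cap B_{2r}(x)\subset\{|z_3|<1/2\},
\end{equation}
and define
\[
b^2:=\int_{B_{2r}(x)}|A'|^2+\frac{|\bnu'-\be|^2}{r^2}\ d\mu',\qquad N(\Gamma'):=-\frac1{r^3}\int\chi'\,\zeta(z_3)\,\bar\Delta k(\bar z)\ dy.
\]
The function $\chi'$ is constant on each of the two sets $\{|\bar z|<1,\ 1/2\le\pm z_3<1\}$. Since $\int k\,d\bar z=0$, this gives
\begin{equation}\label{eq:s1}
\int(\bnu'\cdot\be)\,g\ d\mu'=\int\chi'\,\be\cdot\nabla g\ dy=0.
\end{equation}
On $\Gamma'$ we have $\nabla g=r^{-1}\zeta\bar\nabla k\perp\be$. The divergence theorem on $\Gamma'$, applied to $g\be$, yields
\[
\int H'(\bnu'\cdot\be)\,g\ d\mu'=-\frac1r\int(\bnu'\cdot\be)\,\bnu'\cdot(\zeta\bar\nabla k)\ d\mu'.
\]
On the right we insert $\bnu'\cdot\be=1-\frac12|\bnu'-\be|^2$ and use $\nabla\chi'=-\bnu'\mu'$. The result is
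\begin{equation}\label{eq:s2}
\Big|\frac1r\int H'(\bnu'\cdot\be)\,g\ d\mu'-N(\Gamma')\Big|\le cb^2.
\end{equation}
Near $\Gamma'\cap B_{2r}(x)$ we have $\bphi=\psi(\bar z)\be$, so that on this set
\[
\bnu'\cdot(P':\nabla^2)\bphi=r^{-2}(\bnu'\cdot\be)\big(g-\bnu'\cdot(\bar\nabla^2\psi)\bnu'\big),\qquad|\bnu'\cdot(\bar\nabla^2\psi)\bnu'|\le c|\bnu'-\be|.
\]
We insert this into \eqref{eq:var}. The product of $c_0$ with the leading term drops out by \eqref{eq:s1}. The remaining part of this expression and the terms containing $\nabla\bphi$ contribute at most $c\kappa b^2/r+Cr$, by Young's inequality and $\mu'(B_{2r}(x))\le cr^2$. With \eqref{eq:s2} we obtain
\begin{equation}\label{eq:s3}
|r\kappa^{-1}\delta\E(\Gamma')\bphi+N(\Gamma')|\le cb^2+Cr^2.
\end{equation}

\emph{Step 2: the surface $\Gamma$.} By \eqref{eq:flat} and $a\le c\eps$, Step 1 applies to $\Gamma$ itself, with $b\le ca$. On $\Gamma\cap B_{2r}(x)$ we have $|k(z)-(\bnu\cdot\be)g|\le c(|z_3|+|\bnu-\be|)$. Hence $\norm{k(z)-(\bnu\cdot\be)g}_{L^2(\Gamma)}\le cra$, and \eqref{eq:s2} gives
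\begin{equation}\label{eq:s4}
|rZ_r(x)-N(\Gamma)|\le ca^2.
\end{equation}
In the same way \eqref{eq:s1} gives $|\int k(z)\,d\mu|\le cr^2a$. The mean value $\bar H$ of $H$ over $\Gamma\cap B_r(x)$ satisfies $|\bar H|\le ca/r$. Writing $H=(H-\bar H)+\bar H$ in the definition of $Z_r(x)$ and using Lemma \ref{lem:loc}, we obtain \eqref{eq:tail}.

\emph{Step 3: the surface $\Gamma'$.} The left-hand side of \eqref{eq:key} is always bounded by $C$. We may therefore assume that $w$ lies below a small absolute constant. Let $\xi_0\in C_0^\infty(B_{1/4}(0))$ be nonnegative and equal to $1$ on $B_{1/8}(0)$. For $y_0\in B_{2r}(x)$ set
\[
W(y_0):=\frac1{r^2}\int\xi_0\Big(\frac{y-y_0}r\Big)\bnu\ d\mu=\frac1{r^3}\int\chi\,(\nabla\xi_0)\Big(\frac{y-y_0}r\Big)\,dy,
\]
and define $W'$ analogously. Then $|W-W'|\le cw$. By Lemma \ref{lem:loc} and the smallness of $\eps$, we have $|W|\ge1/c$ on $\Gamma$ and $|W'|\ge1/c$ on $\Gamma'$. So $W\ne0$ at every point of $\Gamma'\cap B_{2r}(x)$, and such a point lies within distance $r/4$ of $\Gamma$. By \eqref{eq:flat} it satisfies $|z_3|\le1/4+c\eps$. This proves \eqref{eq:slab}.

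Likewise there is a point $x'\in\Gamma'$ with $|x-x'|<r/4$. Let $\be'$ be the vector from \eqref{eq:flat} for $\Gamma'$, $x'$, and the radius $3r$. Then $|W(x)-s\be|\le ca$ and $|W'(x)-s'\be'|\le ca'$ with numbers $s\ge1/c$ and $s'\ge0$. Consequently
\[
|\be-\be'|\le2|s\be-s'\be'|/s\le c(a+a'+w),
\]
and thus $b\le c(a+a'+w)$. Finally, $|N(\Gamma)-N(\Gamma')|\le cw$. Now \eqref{eq:key} follows from \eqref{eq:s3} and \eqref{eq:s4}.
\end{proof}

We state the resulting estimate under hypotheses that our approximate solutions will satisfy. Let $T\le1$ be a power of $2$, $I:=[0,T)$, and $n\in\mathbb N$ with $2^{-3n}\le T$. Let $B$ be a ball containing the $1$-neighborhood of $K$, and let $J$ denote convolution with an even mollifier supported in a ball of radius $2^{-4n}$. Dyadic intervals are taken to be half-open.

\begin{Proposition}\label{prop:est}
Let $\Gamma(t)\subset K$, $t\in I$, be smooth, $R$-regular surfaces, piecewise constant in $t$. Assume that $\bu,\bv\in L^{2q}(I\times B)$, $\Sigma\in L^q(I\times B)$, and $\ff\in L^2(I\times B)$ have norms at most $M$, and that the following holds.
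\begin{itemize}
\item[\rm(i)] $\norm{\nabla A}_{L^2(\Gamma(t))}\le2^{n/2}$ for all $t$.
\item[\rm(ii)] For all smooth, solenoidal $\bphi$ supported in the $R$-neighborhood of $K$,
\begin{equation}\label{eq:mom}
\frac{d}{dt}\int\bu\cdot\bphi\ dx=\int\Sigma:\nabla\bphi+\ff\cdot\bphi\ dx-\delta\E(\Gamma(t))J\bphi.
\end{equation}
\item[\rm(iii)] There are finitely many times $t_l$ and smooth families of $R$-regular surfaces $\Gamma_l^\sigma\subset K$, $0\le\sigma\le\sigma_l$, with $\sum_l\sigma_l\le M$, such that
\[
\Big|\int(\chi(t)-\chi(s))\xi\ dx\Big|\le\int_{I'}\int|\bv||\nabla\xi|\ dxdt'+\sum_{t_l\in I'}\int_0^{\sigma_l}\int_{\Gamma_l^\sigma}|H\xi|\ d\mu d\sigma
\]
for all $\xi\in C^1_0(B)$, all dyadic intervals $I'\subset I$ of length at least $2^{-3n}$, and all $s,t\in I'$.
\end{itemize}
Then, with a constant $C$ that may depend on $M$ and $T$ but not on $n$,
\begin{equation}\label{eq:est}
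\int_I\sum_j2^{\alpha j}\big(a_j(\Gamma(t))+d_j(\Gamma(t))\big)\ dt\le C.
\end{equation}
\end{Proposition}

\begin{proof}
We claim that for all $j\ge0$
\begin{equation}\label{eq:dj}
\int_Id_j(\Gamma(t))\ dt\le c\eps\int_Ia_j(\Gamma(t))\ dt+C\,2^{-2\alpha j}.
\end{equation}
Only finitely many smooth surfaces occur, so $\int_I\sum_j2^{\alpha j}a_j\,dt$ is finite. For small $\eps$, \eqref{eq:est} therefore follows from \eqref{eq:dj} and Lemma \ref{lem:ell} by absorption.

Fix $t\in I$, $r=r_j$, and a family $(x_i)\subset\Gamma(t)$ as in the definition of $d_j$. It has at most $cr^{-2}$ members. The balls $B_{13r}(x_i)$ have bounded overlap and lie in one ball of radius $R/4$. By Lemma \ref{lem:loc}, every $R$-regular $\Gamma'$ thus satisfies
\begin{equation}\label{eq:quad}
\Big(\sum_i\norm{A'}_{L^2(B_{13r}(x_i))}^4\Big)^{1/2}\le ca_j(\Gamma')\Big(\sum_i\norm{A'}_{L^2(B_{13r}(x_i))}^2\Big)^{1/2}\le c\eps\,a_j(\Gamma').
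\end{equation}
If $j>n$, then \eqref{eq:tail}, \eqref{eq:quad}, and (i) give $d_j\le c\eps a_j+c2^{-j/2}$. This implies \eqref{eq:dj}.

Now let $j\le n$ and $\tau:=\min\{T,2^{-\lfloor5j/2\rfloor}\}$, so that $\tau$ is comparable to $r^{5/2}$. Let $I'\ni t$ be the dyadic interval of length $\tau$. Choose $\vartheta\in C^\infty$ supported in the interior of $I'$ with $\int\vartheta\,ds=1$, $0\le\vartheta\le c/\tau$, and $|\vartheta'|\le c/\tau^2$. Let $\bphi_i$ be the field from Lemma \ref{lem:key} for $\Gamma(t)$, $x_i$, and $r$, and set $B^i:=B_{4r}(x_i)$. We apply \eqref{eq:key} with $\Gamma'=\Gamma(s)$ and integrate against $\vartheta(s)$. By \eqref{eq:quad} and Minkowski's inequality,
\begin{equation}\label{eq:sum}
\norm{(rZ_r(x_i))_i}_{\ell^2}\le c\eps\Big(a_j(\Gamma(t))+\frac1\tau\int_{I'}a_j(\Gamma(s))\,ds\Big)+C\norm{(F_i+w_i)_i}_{\ell^2}+Cr,
\end{equation}
where $F_i:=r|\int\vartheta(s)\,\delta\E(\Gamma(s))\bphi_i\,ds|$ and $w_i$ is the supremum of the corresponding numbers $w$ over $s\in I'$.

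We have $|\delta\E(\Gamma(s))(J\bphi_i-\bphi_i)|\le C2^{-4n}r^{-3}\le Cr$. Testing \eqref{eq:mom} with $\vartheta$ and using $\int_{B^i}|\bu|\,dx\le cr^{3/2}\norm{\bu}_{L^2(B^i)}$, we find
\[
F_i\le\frac C\tau\int_{I'}\frac{r^{5/2}}\tau\norm{\bu}_{L^2(B^i)}+\norm{\Sigma}_{L^1(B^i)}+\norm{\ff}_{L^1(B^i)}\ ds+Cr^2.
\]
Similarly, (iii) gives
\[
w_i\le\frac c\tau\int_{I'}\frac\tau{r^{5/2}}\norm{\bv}_{L^2(B^i)}\ ds+\frac c{r^2}\sum_{t_l\in I'}\int_0^{\sigma_l}\norm{H}_{L^2(\Gamma_l^\sigma\cap B^i)}\ d\sigma.
\]
By the choice of $\tau$, both $r^{5/2}/\tau$ and $\tau/r^{5/2}$ are bounded by $C$. The balls $B^i$ have bounded overlap, and their union has volume at most $cr$. Since $\frac12-\frac1{2q}=2\alpha$, H\"older's inequality yields
\[
\norm{(F_i+w_i)_i}_{\ell^2}\le\frac{Cr^{2\alpha}}\tau\int_{I'}m(s)\ ds+\frac C{r^2}\sum_{t_l\in I'}\sigma_l,
\]
where $m:=1+\norm{\bu}_{L^{2q}(B)}+\norm{\bv}_{L^{2q}(B)}+\norm{\Sigma}_{L^q(B)}+\norm{\ff}_{L^2(B)}$. We insert this into \eqref{eq:sum}, take the supremum over the families $(x_i)$, and integrate over $t\in I$. The first term contributes $Cr^{2\alpha}$, and the second one $C\tau r^{-2}\sum_l\sigma_l\le Cr^{1/2}$. As $2\alpha\le1/2$, this proves \eqref{eq:dj}.
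\end{proof}

This was the last smallness condition on $\eps$. Thus $\eps$ and $\eps_1$ depend only on $p$.

\subsection{The regularized and decoupled system}

We use a splitting in time; such schemes have been used for fluid-shell problems since \cite{MC}. Fix admissible data, on which $C$ may now depend as well. Choose $0<d\le1$ with $3d<\dist(\Gamma_0,\pa\Omega)$, let $K$ be the closed $d$-neighborhood of $\Gamma_0$, and choose $R\le d$ such that $\Gamma_0$ is strictly $R$-regular. We call a surface \emph{good} if it is strictly $R$-regular and lies in the interior of $K$.

Let $\Gamma_0^n$ be good, smooth approximations of $\Gamma_0$ from Lemma \ref{lem:smooth}. Let $(\Omega_n)$ be an exhaustion of $\Omega$ by bounded smooth domains containing the $2d$-neighborhood of $\Gamma_0$, and let $\bu_0^n\in L^2_{\dv}(\Omega_n)$ converge to $\bu_0$ in $L^2$. For large $n$ we take $J$ as above and a step size $h\le2^{-3n}$, a power of $2$ to be chosen below. Set $t_l:=lh$, $\Gamma^0_0:=\Gamma_0^n$, and $\bu(0):=\bu_0^n$. For $l=0,1,\dots$ we perform three steps.

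\emph{1. Relaxation.} Let $(\Gamma_l^\sigma)$ be the mean curvature flow starting from $\Gamma_l^0$. Run it until the first $\sigma_l\ge0$ at which $\norm{\nabla A}_{L^2}\le2^{n/2}$. Set $\Gamma(t):=\Gamma_l^{\sigma_l}$ for $t\in[t_l,t_{l+1})$. The physical time does not advance in this step.

\emph{2. Fluid.} Continue $\bu$ to $[t_l,t_{l+1}]$ as a solution of \eqref{eq:mom}, for all solenoidal $\bphi\in C_0^\infty(\Omega_n)$, with
\[
\Sigma:=J(J\bu\otimes J\bu)-S(\chi,D\bu).
\]
The coefficient $\chi$ and the elastic force are constant in time, and the latter is a bounded functional on $L^2$. The convective term is locally Lipschitz from $L^2$ to $L^2$ and vanishes when tested with $\bu$. Since $W^{1,p}_0(\Omega_n)$ embeds compactly into $L^2(\Omega_n)$, Galerkin's method and monotonicity \cite{Li} give a solution in $C([t_l,t_{l+1}],L^2_{\dv}(\Omega_n))\cap L^p((t_l,t_{l+1}),W^{1,p}_0(\Omega_n))$ for which $\bu$ itself is an admissible test function.

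\emph{3. Transport.} For $t\in[t_l,t_{l+1})$ let $\hat\Gamma(t)$ be the image of $\Gamma(t_l)$ under the flow of the smooth, solenoidal field $J\bu$ from $t_l$ to $t$. Let $\Gamma_{l+1}^0$ be the image at $t_{l+1}$.

The surfaces of steps 1 and 3, in their order of appearance, form a path of smooth embeddings that is continuous in $C^2$. We stop the scheme at $t=1$ or at the first surface on this path that is not good. This makes sense because goodness is an open condition along the path, by Remark \ref{rem:open}. By Proposition \ref{prop:comp}, all surfaces up to and including the last one are $R$-regular and lie in $K$.

Step 1 cannot break down earlier. Indeed, as long as it runs, Lemma \ref{lem:mcf} and $\E\ge0$ bound $\int\norm{\nabla A}_{L^2}^2\,d\sigma$. Hence they bound its duration and $\iint|A|^4\,d\mu d\sigma$, and the flow stays smooth by Proposition \ref{prop:mcf}.

The enclosed regions evolve as follows. For $\xi\in C_0^1(\setR^3)$, in steps 3 and 1 respectively,
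\begin{equation}\label{eq:kin}
\frac d{dt}\int\hat\chi\,\xi\ dx=\int\hat\chi\,J\bu\cdot\nabla\xi\ dx,\qquad\frac d{d\sigma}\int\chi_l^\sigma\,\xi\ dx=-\int_{\Gamma_l^\sigma}H\xi\ d\mu.
\end{equation}

\begin{Proposition}\label{prop:scheme}
Let $h$ be sufficiently small, depending on $n$. At any moment of the scheme, let $t$ be the physical time, $\Gamma^\sharp$ the current surface on the path, and $\bar\sigma$ the total duration of the relaxation so far. Then
\begin{equation}\label{eq:enapp}
\begin{aligned}
\frac12\norm{\bu(t)}_{L^2}^2+\E(\Gamma^\sharp)&+\int_0^t\int S(\chi,D\bu):D\bu\ dxds+\frac\kappa42^n\bar\sigma\\
&\le\frac12\norm{\bu_0^n}_{L^2}^2+\E(\Gamma_0^n)+\frac1n+\int_0^t\int\ff\cdot\bu\ dxds.
\end{aligned}
\end{equation}
Moreover, there is a $T>0$ such that for all large $n$ the scheme does not stop before time $T$.
\end{Proposition}

\begin{proof}
We write $C_n$ for constants that may depend on $n$ but not on $h$. Testing step 2 with $\bu$ gives
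\[
\frac12\frac d{dt}\norm{\bu}_{L^2}^2+\int S(\chi,D\bu):D\bu\ dx=\int\ff\cdot\bu\ dx-\delta\E(\Gamma(t))J\bu.
\]
Since $|\delta\E(\Gamma(t))J\bu|\le C_n\norm{\bu}_{L^2}$, we get $\norm{\bu}_{L^2}+\norm{J\bu}_{C^3}\le C_n$. The flow map in step 3 is therefore within $C_nh$ of the identity in $C^2$. It changes the normal and the area element by at most $C_nh$, and $A$ by at most $C_nh(1+|A|)$. By \eqref{eq:var},
\[
\frac d{dt}\E(\hat\Gamma(t))=\delta\E(\hat\Gamma(t))J\bu\le\delta\E(\Gamma(t))J\bu+C_nh.
\]
We choose $h$ with $C_nh\le1/n$, add the two relations, and use Lemma \ref{lem:mcf} in step 1. This proves \eqref{eq:enapp}. As in Subsection 1.3, it bounds $\bu$ and $\Sigma$ independently of $n$, and it gives $\bar\sigma\le C2^{-n}$.

Suppose that the second claim is false. Then, for a subsequence, the scheme stops at times $s_n\to0$ with surfaces $\Gamma_n^\sharp\subset K$ that are $R$-regular but not good. By \eqref{eq:kin}, $\chi_n^\sharp\to\chi_0$ in the sense of distributions. Hence $\Gamma_n^\sharp\to\Gamma_0$ by Proposition \ref{prop:comp}. By \eqref{eq:mom}, the velocities at time $s_n$ converge to $\bu_0$ weakly in $L^2$. The lower semicontinuity of the kinetic energy and \eqref{eq:enapp} now give $\limsup\E(\Gamma_n^\sharp)\le\E(\Gamma_0)$.

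By \eqref{eq:conv}, the areas and the integrals of $H$ converge. So every limit of the measures $(H_n^\sharp)^2\mu_n^\sharp$ dominates $H_0^2\mu_0$ and has at most the same mass. It therefore equals $H_0^2\mu_0$. By Remark \ref{rem:open}, $\Gamma_n^\sharp$ is good for large $n$, a contradiction.
\end{proof}

We may take $T\le1$ to be a power of $2$. The approximate solutions then satisfy the hypotheses of Proposition \ref{prop:est} with $\bv=J\bu$ and with $M$ independent of $n$. Indeed, (i) and (ii) hold by construction, and (iii) follows from \eqref{eq:kin} because the intervals $I'$ are unions of time steps.

\subsection{Limiting process}

We call a weak solution in $[0,T)$ \emph{regular} if it has three properties: it satisfies \eqref{eq:energy} for all $t<T$; on each compact subinterval its surfaces are $R$-regular with a common $R$; and almost all of its surfaces are of class $C^{1,\alpha}$.

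\begin{Proposition}\label{prop:local}
For all admissible data there is a regular weak solution in some interval $[0,T)$.
\end{Proposition}

\begin{proof}
Let $(\Gamma_n,\bu_n)$ be the approximate solutions in $I=[0,T)$, and write $J_n$ for $J$. We pass to subsequences without notice.

By \eqref{eq:mom}, the functions $t\mapsto\int\bu_n\cdot\bphi\,dx$ are equicontinuous for each solenoidal $\bphi\in C_0^\infty(\Omega)$. Hence $\bu_n(t)\to\bu(t)$ weakly in $L^2(\setR^3)$ for all $t$, where $\bu$ is weakly continuous with values in $L^2_{\dv}(\Omega)$ and $\bu(0)=\bu_0$. For each ball $B$ the sequence is bounded in $L^p(I,W^{1,p}(B))$. Ehrling's lemma and interpolation give $\bu_n\to\bu$ in $L^s(I\times B)$ for all $s<5p/3$. Consequently
\begin{equation}\label{eq:convec}
J_n(J_n\bu_n\otimes J_n\bu_n)\to\bu\otimes\bu\quad\text{in }L^s(I\times B),\quad1\le s<5p/6.
\end{equation}

By \eqref{eq:kin} we have $|\int(\chi_n(t)-\chi_n(s))\xi\,dx|\le C(|t-s|+2^{-n})\norm{\xi}_{C^1}$, and the same holds with $\hat\chi_n(t)$ in place of $\chi_n(t)$. Together with the bound in $BV$, this shows that $\chi_n$ and $\hat\chi_n$ converge in $L^1(\setR^3)$, uniformly in $t$, to some $\chi\in C(I,L^1(\setR^3))$ with $\chi(0)=\chi_0$. By Proposition \ref{prop:comp}, $\chi(t)$ belongs to an $R$-regular surface $\Gamma(t)\subset K$, and
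\begin{equation}\label{eq:surf}
\Gamma_n(s_n)\to\Gamma(t),\quad\hat\Gamma_n(s_n)\to\Gamma(t),\quad\Gamma(s_n)\to\Gamma(t)\qquad\text{whenever }s_n\to t.
\end{equation}
Again by \eqref{eq:kin}, $\pa_t\hat\chi_n+\dv(\hat\chi_nJ_n\bu_n)$ is a measure of total variation at most $C2^{-n}$. Hence $\pa_t\chi+\dv(\chi\bu)=0$.

Next we treat the elastic force. Fix a test function $\bphi$. Since $J_n\bphi\to\bphi$ in $C^2$, we may omit $J_n$. By \eqref{eq:conv} and dominated convergence, the terms of \eqref{eq:var} that are at most linear in the curvature converge in $L^1(I)$. The remaining ones add up to
\[
Q_n(t):=\int H_n\,\Psi(t,y,\bnu_n):A_n\ d\mu_n
\]
with a continuous $\Psi$. Let $Q_n^j$ be this integral with the first factor replaced by $\langle H_n\rangle_{r_j}$, and define $Q$ and $Q^j$ in the same way for $\Gamma(t)$. Proposition \ref{prop:est} and Lemma \ref{lem:ell} give
\[
\int_I|Q_n-Q_n^j|\ dt\le C\int_I\norm{H_n-\langle H_n\rangle_{r_j}}_{L^2(\Gamma_n(t))}\ dt\le C2^{-\alpha j}.
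\]
For fixed $j$ and $t$, \eqref{eq:conv} shows that $\langle H_n\rangle_{r_j}\to\langle H\rangle_{r_j}$ uniformly in $\setR^3$. Therefore $Q_n^j\to Q^j$ pointwise and boundedly. By lower semicontinuity and Fatou's lemma, the last estimate also holds for $Q-Q^j$. Letting first $n$ and then $j$ tend to infinity, we obtain $Q_n\to Q$ in $L^1(I)$.

The same semicontinuity argument, applied to \eqref{eq:est}, shows that $\sup_j2^{\alpha j}a_j(\Gamma(t))<\infty$ for almost all $t$. For such $t$, by \eqref{eq:conf}, the $L^2$-norm of $\Delta X$ over discs of radius $r$ is $O(r^\alpha)$ in each chart. By the Morrey estimates for the Laplacian, $X$ and hence $\Gamma(t)$ are of class $C^{1,\alpha}$.

It remains to identify the extra stress. By \eqref{eq:surf}, the set of all $(t,x)\in(0,T)\times\Omega$ with $x\notin\Gamma(t)$ is open, and it has full measure. Consider a cylinder compactly contained in it. For large $n$, this cylinder keeps a fixed distance from $\Gamma_n(t)$, and $\chi_n=\chi$ is constant on it. The elastic force thus vanishes for test functions supported in the cylinder. In view of \eqref{eq:convec}, Theorem \ref{thm:lip} applies. A diagonal argument gives $D\bu_n\to D\bu$ almost everywhere in $I\times\Omega$. By Vitali's theorem, $S(\chi_n,D\bu_n)\to S(\chi,D\bu)$ in $L^1_{\rm loc}$. This proves \eqref{eq:weak}. Finally, \eqref{eq:energy} follows from \eqref{eq:enapp} with $\Gamma^\sharp=\hat\Gamma_n(t)$, by lower semicontinuity and Fatou's lemma.
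\end{proof}

\subsection{Continuation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We order the regular weak solutions for the given data by extension. By Proposition \ref{prop:local} and Zorn's lemma there is a maximal one, defined in $[0,T_1)$. If $T_1=\infty$ or contact occurs at $T_1$, we set $T^*:=T_1$. Suppose that neither is the case.

We first show that the solution has a limit at $T_1$. By \eqref{eq:energy}, the energy and the dissipation are bounded on $[0,T_1)$. The function $t\mapsto\int_{\Gamma(t)}G\,d\mu$ is continuous by Proposition \ref{prop:comp}, hence constant by Lemma \ref{lem:smooth}. So $\norm{A}_{L^2(\Gamma(t))}$ is bounded as well, and \eqref{eq:weak} shows that $\bu(t)$ converges weakly to some $\bu_1\in L^2_{\dv}(\Omega)$ as $t\nearrow T_1$.

By \eqref{eq:mono}, each unit ball centered on $\Gamma(t)$ carries a fixed amount of the measure $(1+H^2)\mu$. As $\Gamma(t)$ is connected, its diameter is bounded. The transport equation shows that the enclosed volume is constant and that $|\frac d{dt}\int\chi\xi\,dx|\le C\norm{\nabla\xi}_{L^\infty}$. Taking for $\xi$ a cut-off function of a large ball, we see that the enclosed region always meets a fixed ball. Thus the surfaces stay in a compact set. By the bound in $BV$, $\chi(t)$ converges in $L^1$ to some $\chi_1\ne0$.

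Every sequence $s_n\nearrow T_1$ has a subsequence along which $\mu$ and $H^2\mu$ converge. Since there is no contact, Proposition \ref{prop:lim} applies to it. Hence $\chi_1$ belongs to an admissible surface $\Gamma_1\subset\Omega$, and $(\Gamma_1,\bu_1)$ satisfies \eqref{eq:energy} at $t=T_1$. We can therefore start a regular solution from $(\Gamma_1,\bu_1)$ at time $T_1$. By the continuity of $\chi$ and the weak continuity of $\bu$, the two pieces together form a weak solution, and it satisfies \eqref{eq:energy}.

If the surfaces $\Gamma(t)$, $t<T_1$, were $R$-regular with a common $R$, this extension would be regular, contradicting maximality. So there are times $s_n\nearrow T_1$ such that $\Gamma(s_n)$ is not $1/n$-regular. By Proposition \ref{prop:lim}, the corresponding measure $\lambda$ has an atom of mass at least $\eps_1^2$. By \eqref{eq:drop}, inequality \eqref{eq:energy} then holds at $T_1$ with the additional term $\kappa\eps_1^2/2$ on its left-hand side.

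We now take a maximal regular solution in $[T_1,T_2)$ starting from $(\Gamma_1,\bu_1)$, and repeat the argument. After $m$ restarts,
\[
E(T_m)+m\,\frac{\kappa\eps_1^2}2\le E(0)+\int_0^{T_m}\int_\Omega\ff\cdot\bu\ dxdt.
\]
By \eqref{eq:energy}, the right-hand side stays bounded if $T_m$ does. Hence either the process ends after finitely many steps, with contact or with an infinite interval, or $T_m\to\infty=:T^*$. In each case (a)--(d) hold.
\end{proof}

\appendix
\section{Appendix}

We identify an integral $2$-varifold in $\setR^3$ with its weight measure $\mu$ and denote its generalized mean curvature vector by $\mathbf H$. Let $\mathcal V$ be the class of compactly supported integral $2$-varifolds with $\mathbf H\in L^2(\mu)$. It contains the area measures of admissible surfaces and of smooth closed immersed surfaces.

\begin{Proposition}\label{prop:var}
For $\mu\in\mathcal V$, $x\in\setR^3$, and $0<r<\rho$ we have
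\begin{equation}\label{eq:mono}
\frac{\mu(B_r(x))}{r^2}\le\frac32\,\frac{\mu(B_\rho(x))}{\rho^2}+\int_{B_\rho(x)}|\mathbf H|^2\ d\mu.
\end{equation}
The density exists at every point and satisfies the Li--Yau inequality $16\pi\,\Theta(\mu,x)\le\int|\mathbf H|^2\,d\mu$. If $\mu_n\in\mathcal V$ are supported in a fixed compact set, $\mu_n\to\mu$, and $\int|\mathbf H_n|^2\,d\mu_n$ is bounded, then $\mu\in\mathcal V$ and $\int|\mathbf H|^2\,d\mu\le\liminf\int|\mathbf H_n|^2\,d\mu_n$.
\end{Proposition}
\begin{proof}
See \cite{LY,Si} and \cite[Appendix A]{KS04}. The last assertion follows from Allard's compactness theorem \cite{Al}.
\end{proof}

\begin{Theorem}\label{thm:BZ}
For every $\eps>0$ there is an $\eps_1>0$ with the following property. Let $\mu\in\mathcal V$ and $x\in\Gamma:=\supp\mu$, and assume that $(\mu,|\mathbf H|^2\mu)$ satisfies \eqref{eq:small}. Then for every $R\le\rho/2$ there is a map $X$ as in Definition \ref{def:reg}.
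\end{Theorem}
\begin{proof}
This is \cite[Theorem 1.1]{BZ}, after rescaling and restricting the chart to a disc centered at the preimage of $x$.
\end{proof}

\begin{Theorem}\label{thm:RS}
Let $\mu\in\mathcal V$ be induced by an integral current without boundary, for instance $\mu=|\nabla\chi|$ for an indicator function $\chi\in BV$. If $\Theta(\mu,\cdot)<2$ on $\supp\mu$, then $\Theta(\mu,\cdot)=1$ on $\supp\mu$.
\end{Theorem}
\begin{proof}
See \cite[Lemma 3.4]{RS}.
\end{proof}

\begin{Proposition}\label{prop:mcf}
Every smooth, closed, embedded surface is the initial value of a smooth, embedded flow with normal velocity $-H$. Along this flow,
\[
\pa_\sigma d\mu=-H^2d\mu,\quad\pa_\sigma H=\Delta_\Gamma H+|A|^2H,\quad\pa_\sigma|A|^2=\Delta_\Gamma|A|^2-2|\nabla A|^2+2|A|^4.
\]
If the flow exists on a finite interval $[0,\sigma^*)$ and $\int_0^{\sigma^*}\!\int|A|^4\,d\mu d\sigma<\infty$, it extends smoothly beyond $\sigma^*$.
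\end{Proposition}
\begin{proof}
See \cite{Hu} and, for the last assertion, \cite[Theorem 1.1]{XYZ} or \cite{LS}.
\end{proof}

\begin{Theorem}\label{thm:lip}
Let $Q=I\times B$ with a bounded open interval $I$ and a ball $B$, let $S$ be one of the tensors $S^\pm$, and let $\ff\in L^2(Q)$. Assume that the solenoidal fields $\bv_n$ are bounded in $L^\infty(I,L^2(B))\cap L^p(I,W^{1,p}(B))$ and converge to $\bv$ in $L^2(Q)$, that $(\Pi_n)$ converges in $L^s(Q)$ for some $s>1$, and that
\[
\int_Q-\bv_n\cdot\pa_t\bphi+(S(D\bv_n)+\Pi_n):\nabla\bphi-\ff\cdot\bphi\ dxdt=0
\]
for all solenoidal $\bphi\in C_0^\infty(Q)$. Then a subsequence of $(D\bv_n)$ converges to $D\bv$ almost everywhere in $Q$.
\end{Theorem}
\begin{proof}
This is the outcome of applying the solenoidal Lipschitz truncation to $\bv_n-\bv$. See \cite{BDS} and the identification of the extra stress in \cite[Subsection 3.4]{Le}.
\end{proof}

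\end{document}
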